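\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\proof}{\noindent{\em Proof. }}
\newcommand{\qed}{\hfill$\Box$\medskip}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{\bf Determinants and the Correlation Length of the Random Ising Chain}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We find an exact formula for the averaged correlation length of the random
transverse-field Ising chain in both phases, which proves Fisher's exponent
$\nu=2$. On the disordered side of the transition we also prove his full decay
law, with its stretched exponential factor and its power $-5/6$. The method is
to exchange the determinant giving the correlation for a tridiagonal one that
can be evaluated.
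\end{abstract}

\section{Introduction}

We determine here how the averaged ground state correlations of the Hamiltonian
\[-\sum_i J_i\,\sigma_i^z\sigma_{i+1}^z-\sum_i h_i\,\sigma_i^x\]
decay when the couplings are random and the chain is not critical. The
correlation at distance $r$ is an $r\times r$ determinant, which is of Toeplitz
type only when there is no disorder.

This chain is the quantum form of the layered Ising model of McCoy and Wu
\cite{MW}. Shankar and Murthy \cite{SM} found that the correlation length of a
typical sample diverges with exponent 1. Fisher \cite{F} argued that the average
is governed by rare samples, and that its exponent is $\nu=2$.

We assume that the $J_i$ and $h_i$ lie in a fixed compact subset of
$(0,\infty)$, and that there are bounded, nonconstant, i.i.d.\ variables
$\zeta_i$ for which the sums $\sum_{i=k}^{l}(\log(J_i/h_i)-\zeta_i)$ are bounded
by a non-random constant. The basic example is that of i.i.d.\ pairs $(J_i,h_i)$,
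with $\zeta_i=\log(J_i/h_i)$. The disorder need not be strong. Put
\[\delta=\E\,\zeta_0,\qquad \Lambda(t)=\E\,e^{t\zeta_0},\]
and write $\sigma_i$ for $\sigma_i^z$. In the disordered phase, $\delta<0$, let
$G(r)$ be the infinite volume limit of $\la\sigma_0\sigma_r\ra$ with free ends.
In the ordered phase, $\delta>0$, let it be the limit of
$\la\sigma_0\sigma_r\ra-\la\sigma_0\ra\la\sigma_r\ra$ with the end spins fixed
at $+1$.

We prove that the correlation length $\xi$ exists and is given by
\begin{equation}\label{xi}
\frac1\xi:=-\lim_{r\to\infty}\frac{\log\E\,G(r)}{r}=
\begin{cases}-\log\min_{0\le t\le1}\Lambda(t),&\delta<0,\\
-\log\min_{0\le t\le2}\Lambda(-t),&\delta>0.\end{cases}
\end{equation}
If we start from a critical law, for which $\zeta_0$ has variance $v_0$, and
multiply every $J_i$ by $e^\delta$, then Taylor's formula gives
$\xi\sim2v_0/\delta^2$ as $\delta\to0$ from either side. Thus $\nu=2$.

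Suppose next that $\Lambda$ attains its minimum at a point $s\in(0,1)$. In the
family just described this holds for all small $\delta<0$. Then as $r\to\infty$
\begin{equation}\label{main}
\E\,G(r)=\exp\{c_1r+c_2r^{1/3}+c_3\log r+O(1)\},
\end{equation}
where
\[c_1=\log\Lambda(s),\qquad
c_2=-\frac32\left(\pi^2s^2\,\frac{\Lambda''(s)}{\Lambda(s)}\right)^{1/3},\qquad
c_3=-\frac56.\]

There is a companion result for Hankel determinants. Let $B$ be the bidiagonal
matrix with $B_{ii}=J_i$ and $B_{i,i-1}=-h_i$, indexed by $0,1,\dots$, and let
$\varrho$ be the spectral measure of $BB^t$ at the first basis vector. Put
\[H_r[u]=\det\Big(\int\lambda^{i+j}u(\lambda)\,d\varrho(\lambda)\Big)_{i,j=0}^{r-1},
\qquad M_r=\frac{H_r[\lambda^{1/2}]}{(H_r[1]\,H_r[\lambda])^{1/2}}.\]
Under the same condition on $s$,
\begin{equation}\label{hankel}
\E\,M_r=\exp\{c_1r-\tfrac32\log r+O(1)\}.
\end{equation}
Chelkak, Hongler and Mahfouf \cite[Theorem 1.1]{CHM} showed that $M_r$ is the
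magnetization in column $2r$ of the zig-zag layered Ising half-plane with angles
$\theta_k$ when $J_i=\cos\theta_{2i+1}\cos\theta_{2i+2}$ and
$h_i=\sin\theta_{2i}\sin\theta_{2i+1}$. Nonconstant i.i.d.\ angles in a compact
subset of $(0,\pi/2)$ satisfy our assumption, with
$\zeta_i=\log(\cot\theta_{2i+1}\cot\theta_{2i+2})$.

The proof has some resemblance to the work of Basor, Chen and Widom \cite{BCW}
on Hankel determinants. There one views the determinant, in a basis of orthonormal
polynomials, as that of a compressed operator. One then trades this operator for
a simpler one, and controls the exchange in trace norm by writing kernels as
integrals of rank one kernels. Here the operator is the sign of a Jacobi matrix,
and the simpler object is the characteristic polynomial of a section of that
matrix. For $\delta<0$ the outcome is that in every sample $G(r)$ is comparable,
up to a factor depending only on the couplings outside $[0,r]$, to
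\begin{equation}\label{F}
F=e^{S_r}Q^{-1/2},\qquad Q=\sum_{0\le k\le l\le r}e^{2(S_l-S_k)}.
\end{equation}
Here $S_0=0$ and $S_{k+1}-S_k=\zeta_k$. The average of $F$ comes from walks
confined to a strip whose width is of order $r^{1/3}$.

For small $\delta$ we have $c_2\sim-\frac32(2\pi^2/\xi)^{1/3}$, and
(\ref{main}) becomes the law that Fisher \cite{F} obtained by a heuristic
renormalization; see also the review \cite{IM}. Random walk arguments for
boundary and end-to-end quantities were given in \cite{IR,FY}. Earlier rigorous
work includes almost sure exponential decay in strong fields \cite{CKP}, the
inequality $\nu\ge2$ for a finite-size correlation length \cite{CCFS}, and the
analysis of the free energy in a continuum limit \cite{CGG}. We know of no
earlier proof of (\ref{xi}) or (\ref{main}).

\section{Preliminaries}

The letters $c$ and $C$ denote positive non-random constants that do not depend
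on $r$ or on the length of the chain. We write $f\asymp g$ for $cg\le f\le Cg$,
and take $r\ge2$. By assumption $\prod_{k\le i<l}J_i/h_i\asymp e^{S_l-S_k}$, and
this remains true if the index of $h$ is shifted by one. Define
\[Z_-^2=\sum_{k\le0}e^{-2S_k},\qquad Z_+^2=\sum_{k\ge r}e^{2(S_k-S_r)},\qquad
Z=Z_-Z_+.\]
These are independent of $S_0,\dots,S_r$. We have
\begin{equation}\label{Z}
\E\,Z^t\le C\quad\mbox{whenever } t>0\mbox{ and }\Lambda(t)<1,
\end{equation}
by subadditivity if $t\le1$ and by Minkowski's inequality if $t>1$. A star, as
in $F_*$, $Q_*$, $Z_*$, means that $S$ has been replaced by $-S$.

We begin with the Hankel determinants, where the reduction is simplest. The
lower bound below is Peschel's expression for the surface magnetization
\cite{Pe}.

\begin{lemma}\label{LH}
Let $\delta<0$ and $\hat F=e^{S_r}(\sum_{l=0}^re^{2S_l})^{-1/2}$. Then almost
surely $c\hat F\le M_r\le\min(1,CZ\hat F)$.
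\end{lemma}
\proof Let $T=BB^t$ and let $P$ project onto the first $r$ coordinates.
Replacing the powers of $\lambda$ by the orthonormal polynomials of $\varrho$
gives $H_r[u]/H_r[1]=\det Pu(T)P$, determinants being taken on the range of $P$.
Since $PB=PBP$ we get $M_r=\det(PT^{1/2}P)/\det(PBP)$. Write $T^{1/2}=UB^t$,
where $U$ is a partial isometry with $\ker U^t=\ker B^t$. Then
$M_r=\det PUP\le1$.

The solution of $B^t\phi=0$, $\phi_0=1$, satisfies $\phi_k\asymp e^{S_k}$, and so
is square summable. From $U^t\phi=0$ we obtain
$\|PU^tP\phi\|\le\|(I-P)\phi\|$. Hence the contraction $PUP$ has a singular
value at most $\|(I-P)\phi\|/\|P\phi\|\le CZ_+\hat F$, and this bounds $M_r$.

For the other direction, $T\ge BPB^t$ implies $T^{1/2}\ge(BPB^t)^{1/2}$.
Repeating the first paragraph with the $(r+1)\times r$ matrix $BP$ in place of
$B$ gives $M_r\ge|\det PU'|$, where $U'$ is an isometry onto the orthogonal
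complement of $\phi'=(\phi_0,\dots,\phi_r)$ in $\mathbb R^{r+1}$. This minor
has absolute value $\phi_r/\|\phi'\|\asymp\hat F$.\qed

Now consider the spins on an interval $[\ell,\ell']$. We speak of the {\em free
chain}, or of the {\em plus chain} if $\sigma_\ell=\sigma_{\ell'}=1$ and
$h_\ell,h_{\ell'}$ are omitted. Two standard facts will be used.

First, by Trotter's formula the ground state correlations are limits of those of
classical ferromagnets, so they obey the Griffiths and GHS inequalities
\cite{KS,GHS}. Thus expectations of products of spins are nonnegative and
nondecreasing in the $J_i$ and in nonnegative longitudinal fields, while
$\la\sigma_i\sigma_j\ra-\la\sigma_i\ra\la\sigma_j\ra$ is nonnegative and
nonincreasing in those fields. In particular the limits defining $G(r)$ exist,
and $0\le G(r)\le1$.

Second, there is the free fermion formula \cite{LSM,Pf}. Let $A$ be the symmetric
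tridiagonal matrix with zero diagonal and $A_{j,j+1}=a_j$, where $a_{2i}=h_i$
and $a_{2i+1}=J_i$. Its indices run over $2\ell\le j\le2\ell'+1$ for the free
chain and over $2\ell+1\le j\le2\ell'$ for the plus chain. It has even order and
is invertible. The matrix $\Sigma=\mbox{sgn}\,A$ is symmetric and orthogonal,
and it connects only indices of opposite parity. For any set $X$ of bonds,
\begin{equation}\label{wick}
\Big\la\prod_{i\in X}\sigma_i\sigma_{i+1}\Big\ra=\det(O_{ik})_{i,k\in X},\qquad
O_{ik}=\Sigma_{2i+1,2k+2}.
\end{equation}

With $R(\omega)=(A-i\omega)^{-1}$ we have
\begin{equation}\label{sgn}
\Sigma=\frac1\pi\int_0^\infty\big(R(\omega)+R(-\omega)\big)\,d\omega,
\end{equation}
and for $j<k$ Cramer's rule gives
\begin{equation}\label{cramer}
R_{jk}(\omega)=(-1)^{j+k}a_j\cdots a_{k-1}\,
\frac{\det(A_{<j}-i\omega)\,\det(A_{>k}-i\omega)}{\det(A-i\omega)}.
\end{equation}
Subscripts on $A$ indicate principal sections. Let $\tau$ be the product of all
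the $a_j$ occurring in $A$, and define
\[D_A(\omega)=|\det(A-i\omega)|,\qquad
I_n(A)=\frac2\pi\int_0^\infty\frac{\tau\,\omega^n}{D_A(\omega)}\,d\omega.\]
This is the determinant to which everything will be reduced.

\begin{lemma}\label{LI}
(i) The entry of $\Sigma$ joining the first index to the last has absolute value
$I_0(A)$. The entry joining the second index to the next to last has absolute
value $\asymp I_2(A)$.

(ii) For the free chain on $[0,r]$, $I_0\asymp F$.

(iii) For the plus chain on $[0,r]$ or on $[-1,r+1]$, $I_0\asymp F_*$ and
$I_2\ge cF_*/Q_*$.
\end{lemma}
\proof If $\pm\lambda_k$ are the eigenvalues of $A$, then
\[\det(A-i\omega)=\det A\,\prod_k(1+\omega^2/\lambda_k^2).\]
This has constant sign, so (i) follows from (\ref{sgn}) and (\ref{cramer}).

With $q=\sum\lambda_k^{-2}$ the product lies between $1+q\omega^2$ and
$e^{q\omega^2}$. Therefore
\[I_0\asymp\frac{\tau}{D_A(0)}\,q^{-1/2},\qquad
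I_2\ge c\,\frac{\tau}{D_A(0)}\,q^{-3/2}.\]
Now $q$ is the squared Hilbert--Schmidt norm of the inverse of the bidiagonal
block of $A$ joining odd indices to even ones. In case (ii) this block has
diagonal $h_0,\dots,h_r$ and off-diagonal $J_0,\dots,J_{r-1}$. So
$\tau/D_A(0)=\prod J_i/\prod h_i\asymp e^{S_r}$. The nonzero entries of the
inverse have absolute values $h_l^{-1}\prod_{k\le i<l}J_i/h_i$ for
$0\le k\le l\le r$, whence $q\asymp Q$.

In case (iii) the roles of $J$ and $h$ are interchanged. A bounded change in the
range of summation alters $Q_*$ only by a bounded factor.\qed

\section{Trace norm estimates}

Denote by $P_{\le j}$ and $P_{\ge k}$ the coordinate projections, and by
$\|\cdot\|_1$ the trace norm. A section of $A$ of odd order has a null vector,
unique up to a factor, which does not vanish at either end.

\begin{lemma}\label{LT}
Suppose $j<k$, and that $A_{\le j}$ and $A_{\ge k}$ have odd order. Let $\phi^-$
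and $\phi^+$ be their null vectors, with $\phi^-_j=\phi^+_k=1$. Then
\[\|P_{\le j}\Sigma P_{\ge k}\|_1\le\|\phi^-\|\,\|\phi^+\|\;I_0(A_{[j,k]}).\]
\end{lemma}
\proof Let $\omega>0$, and let $R^-$ and $R^+$ be the resolvents of the two outer
sections at $i\omega$. By the resolvent identity the columns of
$P_{\le j}RP_{\ge k}$ are multiples of $R^-e_j$, and its rows are multiples of
$R^+e_k$. So it has rank one, and
\[\|P_{\le j}RP_{\ge k}\|_1=|R_{jk}|\,\frac{\|R^-e_j\|}{|R^-_{jj}|}\,
\frac{\|R^+e_k\|}{|R^+_{kk}|}.\]
The spectral measure $\mu$ of $A_{\le j}$ at $e_j$ is even, because the diagonal
is zero, and $\mu(\{0\})=\|\phi^-\|^{-2}$. Hence
\[\frac{|R^-_{jj}|^2}{\|R^-e_j\|^2}
=\int\frac{\omega^2\,d\mu(\lambda)}{\lambda^2+\omega^2}\ge\|\phi^-\|^{-2},\]
and similarly on the right.

Expanding the determinant shows that $D_A(\omega)$ is a sum over all collections
of disjoint pairs $\{m,m+1\}$ of indices. Each pair contributes a factor $a_m^2$
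and each unpaired index a factor $\omega$. All terms are positive, so
$D_A\ge D_{A_{<j}}D_{A_{[j,k]}}D_{A_{>k}}$. By (\ref{cramer}),
\[|R_{jk}|\le a_j\cdots a_{k-1}/D_{A_{[j,k]}}(\omega).\]
The same bounds hold at $-\omega$. It remains to integrate them in
(\ref{sgn}).\qed

\begin{lemma}\label{LD}
If $\delta<0$ then $cF\le G(r)\le CZF$.
\end{lemma}
\proof By Griffiths' inequality $G(r)$ is at least the correlation in the free
chain on $[0,r]$. By (\ref{wick}) the latter is the minor of the orthogonal
odd--even block of $\Sigma$ obtained by deleting row $2r+1$ and column $0$. It
therefore equals $|\Sigma_{2r+1,0}|$, and Lemma \ref{LI} gives the lower bound.

Now take the free chain on any interval containing $[0,r]$, and put
$\eta=\|P_{\le0}\Sigma P_{\ge2r+1}\|$. We claim that
$\la\sigma_0\sigma_r\ra\le\eta$, and we may assume $\eta<1$.

Among the indices $j\le0$ there is one more even index than odd. So there is a
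unit vector $x$, supported on the even ones, with $P_{\le0}\Sigma x=0$. Write
$\Sigma x=y+y'$, where $y$ is supported on the odd indices in $[1,2r]$ and $y'$
on the indices greater than $2r$. Then $\|y'\|\le\eta$ and
$\|y\|^2=1-\|y'\|^2>0$. The vector $\Sigma y$ has norm $\|y\|$, and its inner
product with $x$ is $\|y\|^2$. Its restriction to $[1,2r]$ therefore has squared
norm at most
\[\|y\|^2-\|y\|^4\le\eta^2\|y\|^2.\]
Thus the contraction $(O_{ik})_{0\le i,k<r}$ has a singular value at most
$\eta$, and the claim follows from (\ref{wick}).

Apply Lemma \ref{LT} with $j=0$ and $k=2r+1$. The nonzero entries of the null
vectors satisfy $|\phi^-_{-2n}|\asymp e^{-S_{-n}}$ and
$|\phi^+_{2r+1+2n}|\asymp e^{S_{r+n}-S_r}$, so $\|\phi^\pm\|\le CZ_\pm$. The
middle section is the matrix of the free chain on $[0,r]$. Hence $\eta\le CZF$,
uniformly in the interval.\qed

\begin{lemma}\label{LO}
If $\delta>0$ then $cF_*^2/Q_*\le G(r)\le C(Z_*F_*)^2$.
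\end{lemma}
\proof By the GHS inequality $G(r)$ is at least the truncated correlation in the
plus chain on $[-1,r+1]$. There $\sigma_0=\sigma_{-1}\sigma_0$ and
$\sigma_r=\sigma_r\sigma_{r+1}$. So by (\ref{wick}) this correlation, which is
nonnegative, equals $|O_{-1,r}\,O_{r,-1}|\asymp I_0I_2$. Lemma \ref{LI} gives the
lower bound.

In any plus chain containing $[-1,r+1]$, split the bonds outside $[0,r]$ into
those on the left and those on the right. With the corresponding blocks of $O$,
set
\[f(z)=\det\begin{pmatrix}O_{--}&zO_{-+}\\ zO_{+-}&O_{++}\end{pmatrix}.\]
This is an even polynomial. By (\ref{wick}), $f(1)=\la\sigma_0\sigma_r\ra$ and
$f(0)=\la\sigma_0\ra\la\sigma_r\ra$.

If $U$ is a contraction then $|\det(U+V)|\le e^{\|V\|_1}$, as one sees by
applying $x\le e^{x-1}$ to the singular values of $U+V$. So
$|f(z)|\le e^{\eta|z|}$, where
\[\eta=\|O_{-+}\|_1+\|O_{+-}\|_1=\|P_{\le0}\Sigma P_{\ge2r+1}\|_1.\]
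If $\eta<1$, Schwarz's lemma on the disc $|z|\le1/\eta$ gives
$f(1)-f(0)\le(e+1)\eta^2$. If $\eta\ge1$ this inequality is trivial.

Finally $\eta\le\|P_{\le1}\Sigma P_{\ge2r}\|_1$, and Lemma \ref{LT} applies with
$j=1$ and $k=2r$. The middle section is now the matrix of the plus chain on
$[0,r]$, and the null vectors are estimated as before with $J$ and $h$
interchanged. Thus $\eta\le CZ_*F_*$.\qed

\section{Estimates for walks in a strip}

In this section the steps of $S$ are i.i.d.\ with mean zero and variance $v>0$,
and are bounded by $K$. Everything applies equally to $-S$. For a large integer
$w$ put
\[\mu(w)=e^{-\pi^2v/2w^2},\qquad d(x)=1+\min(x,w-x).\]
The logarithm of the probability of staying in a strip was found to leading order
by Mogulskii \cite{Mo}. We need the probability itself, up to a bounded factor,
for times of order $w^3$. Notice that at such times
$\mu(w+O(1))^n\asymp\mu(w)^n$.

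For $x\ge0$, $n\ge1$ and real $y$ we have
\begin{equation}\label{R1}
\Pb\big(\min_{k\le n}S_k\ge-x\big)\le\frac{C(1+x)}{\sqrt n},\qquad
\Pb(y\le S_n\le y+1)\le\frac C{\sqrt n}.
\end{equation}
The first bound is in \cite{K}, and the second follows from the Berry--Esseen
theorem. Consequently, for $x,y\ge0$,
\begin{equation}\label{R2}
\Pb\big(x+S_k\ge0\mbox{ for }k\le n,\ \ y\le x+S_n\le y+1\big)
\le\frac{C(1+y)}{n}\,\min\Big(1,\frac{1+x}{\sqrt n}\Big).
\end{equation}
Indeed, the last third of the walk, read backwards, stays below $y+1$, and the
first third stays above $-x$. Given both, the middle third must end in an
interval of length one.

The function $\E[e^{\alpha\zeta_0}\beta^{-1}\sin\beta\zeta_0]$ is smooth and even
in $\beta$. At $\alpha=\beta=0$ it vanishes and has $\alpha$-derivative $v$. So
for small $\beta$ there is $\alpha=O(\beta^2)$ for which
$\lambda(\beta)=\E\,e^{(\alpha+i\beta)\zeta_0}$ is real. Then
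\begin{equation}\label{eig}
\log\lambda(\beta)=-v\beta^2/2+O(\beta^4),\qquad
\E f(x+\zeta_0)=\lambda(\beta)f(x)
\end{equation}
for every function of the form $f(x)=e^{\alpha x}\sin\beta(x+x_0)$.

Given $x\in[0,w]$, let
\[m_n=\max\big(0,-\min_{k\le n}(x+S_k)\big),\qquad Y_n=x+S_n+m_n.\]
Then $Y_{n+1}=(Y_n+\zeta_n)^+$ is the walk reflected at $0$. For fixed $\gamma>0$
define
\[U_n(x)=\E\big[e^{-\gamma m_n};\ Y_k\le w\mbox{ for }k\le n\big].\]

\begin{lemma}\label{LU}
There is a constant $L$ such that for large $w$ and all $n\ge1$
\[U_n(x)\le C\,d(x)\,(n^{-1/2}+w^{-1})\,\mu(w+L)^n.\]
The probability that $x+S_k$ stays in $[0,w]$ for $k\le n$ and ends in $[y,y+1]$,
where $0\le y\le w$, is at most $C\,d(x)\,d(y)\,q_n\,\mu(w+L)^n$, with
$q_n=n^{-3/2}+w^{-3}$.
\end{lemma}
\proof By (\ref{R1}), $\E\,e^{-\gamma m_n}\le C(1+x)n^{-1/2}$. Also $Y_k\le w$
implies $S_k\le w-x$. Hence $U_n(x)\le C\,d(x)\,n^{-1/2}$, which settles the
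case $n\le w^2$.

We have $U_n={\cal T}^n1$, where ${\cal T}$ is the positive operator
\[{\cal T}g(x)=\E\big[e^{-\gamma(x+\zeta_0)^-}g((x+\zeta_0)^+);\ x+\zeta_0\le w\big].\]
Take $x_0=K+2/\gamma$ and $\beta=\pi/(w+2x_0)$ in (\ref{eig}). Then $f>0$ on
$[-K,w+K]$ and $f\asymp d/w$ on $[0,w]$. On $[-K,0]$ we have
$f'/f\le\alpha+1/(x_0-K)\le\gamma$ for large $w$, so that
$e^{\gamma z}f(0)\le f(z)$ there. It follows that
${\cal T}f\le\lambda(\beta)f$. Since $U_{w^2}\le Cf$, we get
$U_n\le C\lambda(\beta)^{n-w^2}f$ for $n\ge w^2$. By (\ref{eig}),
$\lambda(\beta)\le\mu(w+2x_0+1)$ for large $w$, and the first statement follows.

For the second we may assume $n\ge2$. Let $n'=\min(\lfloor n/2\rfloor,w^2)$. The
probability of staying in $[0,w]$ for the first $n-n'$ steps is at most
$U_{n-n'}(x)$. By (\ref{R2}), applied at the end of the interval nearer to $y$,
the remaining steps contribute a factor at most $C\,d(y)/n'$.\qed

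\begin{lemma}\label{LL}
Fix $C_0$. There is an integer $L'$ with the following property. Let $w$ be
large, $5w^2\le r\le C_0w^3$ and $b\in\{0,w\}$, and define
\[{\cal E}=\{-L'\le S_k\le w+L'\mbox{ for }k\le r,\ \ |S_r-b|\le L'\},\]
\[N=\sum_{k=0}^r\big(e^{-2S_k}+e^{-2(w-S_k)}\big).\]
Then $\Pb({\cal E})\ge c\,w^{-3}\mu(w)^r$ and $\E[N\,|\,{\cal E}]\le C$.
\end{lemma}
\proof We show first that for fixed $\eta>0$, for $x\in\{1,w-1\}$ and for
$2w^2\le n\le C_0w^3$,
\begin{equation}\label{half}
\Pb\big(x+S_k\in[0,w]\mbox{ for }k\le n,\ \ |x+S_n-w/2|\le\eta w\big)
\ge c_\eta\,w^{-1}\mu(w)^n.
\end{equation}
Take $x_0=0$ and $\beta=\pi/w$ in (\ref{eig}). This $f$ is nonnegative on $[0,w]$
and nonpositive on the rest of $[-K,w+K]$. Let $n'=n-w^2$, and let ${\cal S}$ be
the event that the walk stays in $[0,w]$ up to time $n'$. By induction,
\[\E[f(x+S_{n'});{\cal S}]\ge\lambda(\beta)^{n'}f(x)\ge c\,w^{-1}\mu(w)^n,\]
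while $\Pb({\cal S})\le Cw^{-1}\mu(w)^n$ by Lemma \ref{LU}. Now $f$ is bounded,
and is at most $C\epsilon$ within distance $\epsilon w$ of the endpoints. So for
a small fixed $\epsilon$, with probability at least $c\,w^{-1}\mu(w)^n$ the event
${\cal S}$ occurs and $x+S_{n'}\in[\epsilon w,(1-\epsilon)w]$. By Donsker's
theorem, the last $w^2$ steps then complete the event in (\ref{half}) with
probability at least $c_\eta$.

Next let $n_0=\lceil\eta^2w^2\rceil$ with $\eta\le1/8$, and let $z,z'$ be within
$\eta w$ of $w/2$. By the Berry--Esseen theorem there are $L_1$ and $c_0>0$,
independent of $\eta$, such that for large $w$
\[\Pb(z'\le z+S_{n_0}\le z'+L_1)\ge c_0\,n_0^{-1/2}.\]
If such a path leaves $[0,w]$, then either its first half, or its second half
read backwards, moves at least $w/4$ from its starting point. By Kolmogorov's
inequality for that half and (\ref{R1}) for the other, the probability of this is
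at most $C\eta^2n_0^{-1/2}$. We fix $\eta$ so that $C\eta^2\le c_0/2$.

Write $r=n_1+n_0+n_2$ with $n_1,n_2\ge2w^2$. Apply (\ref{half}) to the first
$n_1$ steps with $x=1$, and call the endpoint $z$. Apply it also to the reversed
walk $x'-(S_r-S_{r-j})$, $j\le n_2$, where $x'$ is the point of $\{1,w-1\}$
nearer to $b$, and call the endpoint $z'$. Join $z$ to $[z',z'+L_1]$ within
$[0,w]$ by the middle $n_0$ steps. The three groups of steps are independent, and
the resulting path lies in ${\cal E}$ if $L'\ge L_1+2$. This proves the bound
for $\Pb({\cal E})$.

For the last assertion use the Markov property at time $k$, and the second part
of Lemma \ref{LU} for the strip $[-L',w+L']$. Summing over the distance $j$ of
$S_k$ from the nearer end, we find for $0<k<r$ that the $k$th term of $N$ has
integral over ${\cal E}$ at most
\[C\sum_{j\ge0}e^{-2j}(1+j)^2\,q_k\,q_{r-k}\,\mu(w)^r.\]
Moreover $\sum_kq_kq_{r-k}\le C(r^{-3/2}+w^{-3}+rw^{-6})\le Cw^{-3}$. The terms
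$k=0$ and $k=r$ are bounded on ${\cal E}$.\qed

\section{Completion of the proof}

Let $\Pb_t$ be the tilted law, under which the steps are i.i.d.\ with density
$e^{t\zeta}/\Lambda(t)$ relative to their original law. For any nonnegative
function $\Phi$ of $S_0,\dots,S_r$,
\begin{equation}\label{tilt}
\E\,\Phi=\Lambda(t)^r\,\E_t[e^{-tS_r}\Phi].
\end{equation}
Suppose $\Lambda$ has its minimum at $s>0$. Under $\Pb_s$ the steps have mean
zero and variance $v=\Lambda''(s)/\Lambda(s)$, so the last section applies.

\begin{lemma}\label{LA}
If $p>s$ then
\[\E\,F^p\asymp r^{-5/6}e^{c_1r+c_2r^{1/3}},\qquad
\E\,\hat F^p\asymp r^{-3/2}e^{c_1r}.\]
\end{lemma}
\proof Put $\gamma=p-s$. The convex function $g(w)=sw+\pi^2vr/2w^2$ has its
minimum at $w_0=(\pi^2vr/s)^{1/3}$, with $g(w_0)=\frac32sw_0=-c_2r^{1/3}$ and
$g''(w_0)=3s/w_0$. So Laplace's method gives
\begin{equation}\label{lap}
\sum_{w\ge1}w^{-3}e^{-g(w)}\asymp w_0^{-5/2}e^{-g(w_0)}
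\asymp r^{-5/6}e^{c_2r^{1/3}},
\end{equation}
and the terms with $|w-w_0|\le\sqrt{w_0}$ already have a sum of this order. By
(\ref{tilt}) we have to compare $\E_s[e^{-sS_r}F^p]$ with (\ref{lap}).

Let $\rho=\max_{0\le k\le l\le r}(S_l-S_k)$. This is $\max_{k\le r}Y_k$ for the
reflected walk started at $x=0$. We have $S_r\le\rho$ and $F\le e^{S_r-\rho}$.
Decomposing according to $w=\lceil\rho\rceil$ gives
\begin{equation}\label{dec}
\E_s[e^{-sS_r}F^p]\le C\sum_{w\ge0}e^{-sw}u_w,\qquad
u_w=\E_s[e^{-\gamma(w-S_r)};\ \rho\le w]\le1.
\end{equation}
The terms with $2w^2>r$ sum to $O(e^{-c\sqrt r})$. For bounded $w$ we have
$u_w=O(e^{-cr})$, since $\rho\le w$ forbids a sufficiently long run of steps
exceeding some positive constant. Both contributions are negligible.

For the other $w$ let $n=r-w^2$ and write
\[w-S_r=m_n+\big(w-Y_n-(S_r-S_n)\big).\]
If $\rho\le w$ then $w-Y_n-(S_k-S_n)\ge0$ for $n\le k\le r$. Conditioning at time
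$n$ and using (\ref{R2}) and Lemma \ref{LU}, we get
\[u_w\le U_n(0)\cdot Cw^{-2}\sum_{j\ge0}(1+j)e^{-\gamma j}
\le Cw^{-3}\mu(w+L)^r.\]
After a bounded shift of $w$, the sum in (\ref{dec}) is thus at most a constant
times (\ref{lap}).

For the lower bound apply Lemma \ref{LL} with $b=w$ and $|w-w_0|\le\sqrt{w_0}$.
On ${\cal E}$,
\[F^{-2}=\sum_{k\le l}e^{-2S_k}e^{-2(S_r-S_l)}\le CN^2.\]
So Jensen's inequality gives
\[\E_s[e^{-sS_r}F^p;{\cal E}]\ge c\,e^{-sw}\,\Pb_s({\cal E})
\ge c\,w^{-3}e^{-g(w)}.\]
A path belongs to ${\cal E}$ for at most $2L'+1$ values of $w$, and summing over
$w$ completes the proof for $F$.

For $\hat F$, formula (\ref{dec}) holds with $\rho$ replaced by
$\max_{0\le k\le r}S_k$. Then (\ref{R2}) gives $u_w\le C(1+w)r^{-3/2}$, and the
upper bound follows. For the lower bound apply Lemma \ref{LL} to $-S$, with $b=0$
and $w=\lfloor\sqrt{r/5}\rfloor$. The event has probability at least
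$cr^{-3/2}$, and on it $e^{-sS_r}\hat F^p\ge cN^{-p/2}$. Jensen's inequality
finishes the proof.\qed

We can now state the results for all moments.

\begin{theorem}
For every $p>0$,
\[\lim_{r\to\infty}\frac{\log\E\,G(r)^p}{r}=
\begin{cases}\log\min_{0\le t\le p}\Lambda(t),&\delta<0,\\
\log\min_{0\le t\le2p}\Lambda(-t),&\delta>0.\end{cases}\]
In particular (\ref{xi}) holds.
\end{theorem}
\proof If $\delta<0$ put $n=1$. If $\delta>0$ put $n=2$ and replace $\zeta$ by
$-\zeta$. In both cases the steps now have negative mean. Since $Q\ge1$ and
$G(r)\le1$, Lemmas \ref{LD} and \ref{LO} give
\[c\,e^{nS_r}Q^{-2}\le G(r)\le C\min(1,Ze^{S_r})^n.\]
Let $t$ minimize $\Lambda$ on $[0,np]$. Then $t>0$ and $\Lambda(t)<1$. By
independence and (\ref{Z}),
\[\E\,G(r)^p\le C\,\E(Ze^{S_r})^t\le C\Lambda(t)^r.\]

Under $\Pb_t$ the steps have mean $\bar\zeta=\Lambda'(t)/\Lambda(t)\le0$, and
$\bar\zeta=0$ unless $t=np$. With probability tending to one,
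$|S_k-k\bar\zeta|\le r^{2/3}$ for all $k\le r$. On this event both $\log Q$ and
$(np-t)S_r$ are $O(r^{2/3})$. By (\ref{tilt}),
$\E\,G(r)^p\ge\Lambda(t)^re^{-Cr^{2/3}}$ for large $r$.\qed

\begin{theorem}
Suppose $\Lambda$ attains its minimum at $s>0$, and let $p>s$. Then
\[\E\,G(r)^p\asymp r^{-5/6}e^{c_1r+c_2r^{1/3}},\qquad
\E\,M_r^p\asymp r^{-3/2}e^{c_1r}.\]
In particular (\ref{main}) and (\ref{hankel}) hold when $0<s<1$.
\end{theorem}
\proof The hypothesis implies $\delta<0$. The lower bounds follow from Lemmas
\ref{LH}, \ref{LD} and \ref{LA}. For the upper bounds choose $p'\in(s,p]$ with
$\Lambda(p')<1$. Then
\[G(r)^p\le G(r)^{p'}\le C(ZF)^{p'},\qquad M_r^p\le C(Z\hat F)^{p'}.\]
Now use independence, (\ref{Z}), and Lemma \ref{LA} with exponent $p'$.\qed

Some restriction such as $s<1$ is needed in (\ref{main}). If $\Lambda'(1)<0$ then
the steps have negative mean under $\Pb_1$, so $\E_1e^{2\epsilon\zeta_0}<1$ for
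some $\epsilon\in(0,1)$, and hence $\E_1Q^\epsilon\le Cr$. Lemma \ref{LD},
(\ref{tilt}) and Jensen's inequality then give
\[c\,r^{-1/(2\epsilon)}\le\Lambda(1)^{-r}\,\E\,G(r)\le C.\]
So Fisher's stretched exponential is absent far from the transition. This change
of behavior resembles the one between weakly and strongly subcritical branching
processes in a random environment \cite{GKV}.

We have not identified the $O(1)$ term in (\ref{main}) or its dependence on
$\delta$. For $s=1$, and in the ordered phase, we have found only the exponential
rate. It seems likely that the same reduction will also work for couplings with
unbounded logarithms, under suitable moment conditions.

\end{document}
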